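\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{De}{Definition}
\newenvironment{definition}{\begin{De}\rm}{\end{De}}
\newenvironment{proof}{{\it Proof:}\ }{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\Om}{\widetilde\Omega}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\sc The embedded Plateau problem for surfaces\\[2pt] of prescribed weighted mean curvature}\\[1cm]
{\small\bf Abstract}\\[0.3cm]
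\begin{minipage}{13cm}\small
We show that every smooth Jordan curve in $\R^3$ bounds a compact embedded surface of vanishing weighted mean curvature which is smooth up to the boundary. The weight matrix is only required to be smooth and elliptic, so the equation need not be an Euler equation. The curve may be knotted. The same holds for prescribed weighted mean curvature $\cH(x,N)$ if the curve lies in a ball of radius $R$ in which $R|\cH|$ does not exceed the trace of the weight matrix. This extends the existence theorem of Hardt and Simon for minimal surfaces in $\R^3$ to general quasilinear elliptic curvature equations.
\end{minipage}
\end{center}
\vspace{0.6cm}

{\bf\large Introduction}

Let $\Sigma$ be an oriented surface in the open ball $B_R=B_R(0)\subset\R^3$, with unit normal $N$ and shape operator $S=-dN$. By a {\it weight matrix} we mean a symmetric $3\times3$ matrix $G=G(x,N)$, smooth on $B_R\times\Sp$, such that
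\begin{equation}\label{weight}
G(x,N)N=0\qquad\mbox{and}\qquad\langle G(x,N)\xi,\xi\rangle>0\quad\mbox{for }\xi\in N^\perp\setminus\{0\}.
\end{equation}
Given a smooth function $\cH$ on $B_R\times\Sp$, we consider the equation
\begin{equation}\label{eq}
H_G:=\tr\big(G(x,N)S\big)=\cH(x,N).
\end{equation}
For the projection $G=\Pi:=I-N\otimes N$, the weighted mean curvature $H_G$ is the sum of the principal curvatures. The Euler equations of elliptic parametric functionals have the form (\ref{eq}), with $G$ the Hessian of the integrand (see Clarenz and von der Mosel \cite{CM}). Bergner and Dittrich \cite{BD} studied (\ref{eq}) for general weights $G(N)$, where no functional is available. They solved the Dirichlet problem for graphs, assuming among other things a boundary curvature condition and the smallness condition $R|\cH|\le\tr G$.

The corresponding parametric question is the Plateau problem: does a given Jordan curve $\Gamma$ bound a solution of (\ref{eq})? For $G=\Pi$ and $\cH=\cH(x)$, Hildebrandt \cite{Hi} found branched discs under the smallness condition. Hardt and Simon \cite{HS} proved that every smooth $\Gamma$ bounds a smooth embedded minimal surface, and Duzaar and Steffen \cite{DS} extended their boundary regularity theorem to prescribed mean curvature. For anisotropic functionals the results of Hardt \cite{Ha} and White \cite{Wh} require convexity at the boundary. Without convexity, Novack and Resende \cite{NR} recently showed that minimizers have a flat blow-up at each boundary point, and they list full boundary regularity as open. All these works concern variational problems. Eichmair \cite{Ei} solved a non-variational Plateau problem, with $G=\Pi$ and $\cH$ depending on $N$, for curves on the boundary of a barrier domain.

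We solve the Plateau problem for all weights and all smooth curves. Our only assumption is that the spheres about the origin are strict barriers for both orientations:
\begin{equation}\label{barrier}
\tr G(x,N)+\cH(x,N)\langle x,N\rangle>0\qquad\mbox{whenever $x\in B_R$ is a multiple of $N$.}
\end{equation}
This follows from $R|\cH|\le\tr G$, and it is automatic for $\cH\equiv0$. The main result, Theorem \ref{main}, reads:
\begin{quote}\it
If (\ref{barrier}) holds, then every smooth Jordan curve in $B_R$ bounds a compact, oriented, embedded solution of (\ref{eq}) which is smooth up to the boundary.
\end{quote}

As in \cite{SY} and \cite{Ei}, the surface is obtained from graphs in $\R^4$ which become vertical. Our graphs are defined on the infinite cyclic cover of $\R^3\setminus\Gamma$; covering spaces were used for soap films by Brakke \cite{Br}. In \cite{Ei} the graphs have bounded mean curvature, so they almost minimize area. Equation (\ref{eq}) gives no such bound. Two facts replace it. First, the equation for the graphs can be chosen so that their curvature is bounded in $L^2$ with respect to the Lebesgue measure of $\R^3$. This provides an approximate calibration, which takes over the role of minimality. Secondly, the linearisation of (\ref{eq}) can always be put into divergence form by a multiplier depending only on $x$ and $N$.

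In Section 1 we construct the graphs and prove the $L^2$-estimate. Section 2 contains the divergence form and a stability inequality for the level surfaces. In Section 3 we show that their limit is smooth away from $\Gamma$. In Section 4 we bound the number of times it winds around $\Gamma$, and in Section 5 we prove boundary regularity. The existence theorem follows in Section 6.

\subsection{Multivalued graphs and an integral curvature estimate}

From now on we assume (\ref{weight}) and (\ref{barrier}) and fix a smooth Jordan curve $\Gamma\subset B_R$. Smooth means $C^\infty$. We write $X:Y=\tr(X^TY)$ and $|X|^2=X:X$ for matrices. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the data.

We begin with three reductions. After decreasing $R$, the data are smooth and satisfy (\ref{barrier}) on $\ol B_R$. Next we multiply $G$ and $\cH$ by $\tr G/|G|^2$. The new weight has $|G-\Pi|^2=2-(\tr G)^2/|G|^2$, so that
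\begin{equation}\label{cordes}
|G-\Pi|\le\kappa<1 .
\end{equation}
This is the condition of Cordes \cite{Co}. Finally let $R_0:=\max_\Gamma|x|<R_1<R$. We multiply $\cH$ by a cut-off function with values in $[0,1]$ which equals $1$ on $\ol B_{R_0}$ and vanishes outside $B_{R_1}$. This preserves (\ref{barrier}), and our solution will lie in $\ol B_{R_0}$. By compactness there is $\eta\in(0,1)$ with
\begin{equation}\label{eta}
\tr G+\cH\,\langle x,N\rangle\ge\eta\qquad\mbox{whenever }|\Pi x|\le\eta .
\end{equation}

Let $r(x)=\mbox{dist}(x,\Gamma)$. Near $\Gamma$ we use tubular coordinates $(s,r\cos\theta,r\sin\theta)$. Here $s$ is arc length, and the orthonormal frame of the normal bundle is chosen with linking number zero. Then the polar angle extends to a smooth map $\vartheta:\R^3\setminus\Gamma\to\R/2\pi\mathbb Z$ which vanishes outside $B_{R_1}$. We set
$$\Om:=\{(x,\theta)\in(\R^3\setminus\Gamma)\times\R\,:\,\theta\equiv\vartheta(x)\},\qquad T(x,\theta):=(x,\theta+2\pi).$$
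This is a connected cover of $\R^3\setminus\Gamma$ on which $\theta$ is a real function. We lift the Euclidean metric, functions and vector fields to $\Om$ without changing notation.

For $p\in\R^3$ put $q=|p|$, $W=\sqrt{1+q^2}$ and $N=-p/q$. Let $\chi=\chi(q)\in[0,1]$ be smooth, with $\chi=0$ for $q\le\frac12$ and $\chi=1$ for $q\ge1$. The matrix
$$a(x,p):=I-W^{-2}p\otimes p+\chi\,(G-\Pi)$$
is positive definite, and equals $G+W^{-2}N\otimes N$ for $q\ge1$. For large $j\in\mathbb N$ let $\alpha_j$ be a smooth vector field on $\R^3$ which agrees with $D\vartheta$ on $\{r\ge1/j\}$. We consider the Dirichlet problem
\begin{equation}\label{reg}
a(x,p):Dp=\chi\,q\,\big(\cH(x,N)+\delta w\big)\ \mbox{ in }B_R,\qquad p=Dw-j\alpha_j,\qquad w=0\ \mbox{ on }\partial B_R .
\end{equation}

\begin{lemma}\label{exist}
There are $\delta=\delta_j>0$ and solutions $w_j\in C^\infty(\ol B_R)$ of (\ref{reg}) such that $\delta_j(|w_j|+j|\alpha_j|)\to0$ uniformly and $|w_j|\le C$ in $B_R\setminus B_{R_1}$.
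\end{lemma}
\begin{proof}
For $\tau\in[0,1]$ replace $G,\cH,\delta,\alpha_j$ by $G_\tau=\tau G+(1-\tau)\Pi$, $\tau\cH$, $\tau\delta$, $\tau\alpha_j$. This preserves (\ref{eta}). By the Leray--Schauder theory \cite[Theorems 11.8 and 13.7]{GT} it suffices to bound all solutions in $C^1$, independently of $\tau$. For $\tau=0$ we have $w=0$, so let $\tau>0$.

1.) Let $M\ge1+\sup|\alpha_j|$. Suppose that $w+jM|x|$ has an interior maximum at a point $x$ with $w(x)>0$. Then $x\ne0$ and $p=-j(Mx/|x|+\tau\alpha_j)$, so $q\ge1$ and $N=x/|x|+O(1/M)$. Inserting $D^2w\le-jMD^2|x|$ into the equation and multiplying by $|x|/q$, we get
$$\tr G_\tau+\tau\cH\,\langle x,N\rangle\le O(1/M).$$
The error depends on $\alpha_j$ but not on $\delta$ or $\tau$. For large $M=M_j$ this contradicts (\ref{eta}). Minima of $w-jM|x|$ are treated alike, so $|w|\le jM_jR$. We choose $\delta_j=(j^2M_j)^{-1}$.

2.) In the shell $R_1\le|x|\le R$ we have $\alpha_j=0$ and $\cH=0$. Let $h=K(\sqrt{R-R_1}-\sqrt{|x|-R_1})$. If $K$ is large, independently of $j$, then $|Dh|\ge1$ and
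$$a(x,\pm Dh):D^2h\le|Dh|\,\big(2K^{-2}-R^{-1}\tr G_\tau\big)<0 .$$
Since $h$ has infinite slope on the inner sphere, $\pm w-h$ has no positive maximum in the shell. Thus $|w|\le h$ there, which also bounds $|Dw|$ on $\partial B_R$.

3.) In this step constants may depend on $j$. Consider an interior maximum of $q$ with $q>1$, and let a prime denote the derivative $p_k\partial_k$. The skew part of $Dp$ and its derivatives are $O(\tau)$. Hence $p'=O(\tau q)$ at this point. It follows that $|a'|\le C\tau q$ and $|Dp|^2\le Ca_{il}\langle\partial_ip,\partial_lp\rangle+C$. Differentiating the equation, we find
\begin{align*}
0\ge\tfrac12a_{il}\partial_{il}q^2&\ge a_{il}\langle\partial_ip,\partial_lp\rangle+a:(Dp)'-C\tau q\\
&\ge a_{il}\langle\partial_ip,\partial_lp\rangle-C\tau q|Dp|+\tau\delta q^3-C\tau q^2\ \ge\ \tau\delta q^3-C\tau q^2 .
\end{align*}
So $q\le C/\delta$.
\end{proof}

On $\{r>1/j\}$ the field $p$ is the gradient of the function $w_j-j\theta$ on the cover. There we define
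$$n_j:=-\frac pW,\qquad A_j:=\frac1W\,(I+p\otimes p)^{-1/2}\,Dp\,(I+p\otimes p)^{-1/2}.$$
The symmetric matrix $A_j$ is the second fundamental form of the graph. Both $n_j$ and $A_j$ are single-valued.

\begin{lemma}\label{volume}
If $B_{2\rho}(x)\subset B_R$, then, with $C$ independent of $j$,
$$\int_{B_\rho(x)\cap\{r>2/j\}}\big(|A_j|^2+(\dv n_j)^2\big)\,dx\le C\rho .$$
\end{lemma}
\begin{proof}
We omit the index $j$. Since $-Dn$ is conjugate to $A$, we have $\dv n=-\tr A$ and $\tr((Dn)^2)=|A|^2$. Equation (\ref{reg}) reads $\tr A+\chi\,(G-\Pi):A=\chi\,q\,W^{-1}(\cH+\delta w)$. Hence $|\dv n|\le\kappa|A|+C$ by (\ref{cordes}). Every vector field satisfies
$$\tr((Dn)^2)-(\dv n)^2=\partial_{ik}(n_in_k)-2\dv(n\dv n).$$
We multiply by $\vp^2$, where $\vp\in C_c^\infty(B_R\cap\{r>1/j\})$, and integrate by parts. Using $|n|\le1$ and $\kappa<1$ we obtain
$$\int\vp^2|A|^2dx\le C\int\big(\vp^2+|D\vp|^2+|\vp||D^2\vp|\big)dx .$$
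Let $\vp$ be the product of a cut-off function for $B_\rho(x)$ and a function of $r$ which rises from $0$ to $1$ within $(1/j,2/j)$. The second factor contributes at most $Cj^2\,|B_{2\rho}(x)\cap\{r<2/j\}|\le C\rho$.
\end{proof}

We now select a height at which the graph is almost vertical. For $t_j\in[\pi j/2,3\pi j/2]$ put
$$v_j:=w_j-j\theta-t_j,\qquad Z_j:=\{|v_j|\le2,\ r>2/j\}\subset\Om .$$
Over the shell we have $\theta\in2\pi\mathbb Z$ and $|w_j|\le C$, so $Z_j$ lies over $B_{R_1}$ for large $j$. A point of $B_{R_1}$ has at most one lift in $Z_j$, and it has one only for a set of $t_j$ of measure at most $4$. By Lemma \ref{volume} and averaging we can therefore fix $t_j$ such that
\begin{equation}\label{thin}
\int_{Z_j}(1+|A_j|^2)\,dx\le C/j .
\end{equation}
For a regular value $t$, the surface $\Sigma_{j,t}=\{v_j=t\}$ bounds $\{v_j>t\}$ with outer normal $N=-p/q$. For $\vp$ with compact support in $\{r>2/j\}$ the divergence theorem gives
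\begin{equation}\label{flux}
\int_{\Sigma_{j,t}}\vp\,|n_j|\,dA=\int_{\{v_j>t\}}\dv(\vp\,n_j)\,dx .
\end{equation}
Together with Lemma \ref{volume} this yields, whenever $B_{4\rho}(x)$ lies over $B_R\cap\{r>2/j\}$,
\begin{equation}\label{area}
\mbox{area}\big(\Sigma_{j,t}\cap\{q\ge1\}\cap B_\rho(x)\big)\le C\rho^2 .
\end{equation}

\subsection{The linearised equation and a stability inequality}

On an oriented surface we identify the tangent plane with $T_N\Sp$. Let $J$ be its rotation by $\pi/2$, and let $\nabla$ be the covariant derivative of the surface. A semicolon or $\ol\nabla$ denotes the covariant derivative on $\Sp$ at fixed $x$. We set
$$\cL u:=G_{ik}\nabla_{ik}u-G_{ik;l}S_{ik}\nabla_lu .$$
Under a variation with velocity $uN$, the normal changes at the rate $-\nabla u$ and the shape operator at the rate $\nabla^2u+uS^2$. So $H_G$ changes at the rate
\begin{equation}\label{variation}
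\cL u+\tr(GS^2)\,u+O(|S||u|),
\end{equation}
where the last term comes from the dependence of $G$ on $x$. The operator $\cL$ is the one in the equation for the normal in \cite[Theorem 1]{BD}. In general it differs from $\dv(G\nabla u)$ by a drift of the critical size $|S|$. We remove this drift with an invariant density on $\Sp$, much as one does on the torus in periodic homogenization \cite{AL}.

\begin{lemma}\label{divform}
There are smooth functions $m>0$ and $\tilde m$ on $\ol B_R\times\Sp$ such that on every oriented surface in $\ol B_R$
$$\big|\,m\,\cL u-\dv\big((mG+\tilde mJ)\nabla u\big)\big|\le C\,(1+|H_G|)\,|\nabla u| .$$
\end{lemma}
\begin{proof}
Derivatives with respect to $x$ contribute $O(|\nabla u|)$, and we omit them. In two dimensions $G_{ik;l}-G_{il;k}=b_iJ_{lk}$ for a vector field $b$ on $\Sp$. Moreover $GS=H_G\,I+JSGJ$, because a $2\times2$ matrix $X$ satisfies $X-JX^TJ=(\tr X)I$. Hence
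\begin{align*}
m\,\cL u-\dv(mG\nabla u)&=\langle GS\,\ol\nabla m-mJSb,\nabla u\rangle\\
&=\langle JS(GJ\,\ol\nabla m-mb),\nabla u\rangle+H_G\langle\ol\nabla m,\nabla u\rangle,
\end{align*}
while $\dv(\tilde mJ\nabla u)=\langle JS\,\ol\nabla\tilde m,\nabla u\rangle$. So we need $GJ\,\ol\nabla m-mb=\ol\nabla\tilde m$. As $\Sp$ is simply connected, such a function $\tilde m$ exists if
$$\dv_{\Sp}\big(J^TGJ\,\ol\nabla m+mJb\big)=0 .$$
This is the adjoint of an elliptic equation without zero order term on a closed manifold. By the Krein--Rutman theorem its solutions are the multiples of one positive function. With the normalisations $\int_{\Sp}m=1$ and $\int_{\Sp}\tilde m=0$, both functions depend smoothly on $x$.
\end{proof}

On $\{q\ge1,\ r>2/j\}$ let $S$ and $H_G$ refer to the level surfaces of $v_j$, and put $F:=H_G-\cH-\delta_jw_j$. By the coarea formula, $q\,dx=dA\,dt$.

\begin{lemma}\label{stab}
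There is a constant $q_0\ge4$ with the following property. For each $\ve>0$ there is $\sigma>0$ such that for all $x\in\Om$ over $\ol B_{R_1}$ the sets $U_j=B_{\sigma r(x)}(x)\cap\{|v_j|\le1,\ q\ge q_0\}$ satisfy
$$\limsup_{j\to\infty}\int_{U_j}|S|^2\,q\,dx<\ve,\qquad\lim_{j\to\infty}\int_{U_j}F^2\,q\,dx=0 .$$
\end{lemma}
\begin{proof}
1.) Let $\omega=1/q$. The field $-\omega N$ moves each level surface into the following ones. We denote the derivative along it by a subscript $t$. Then $N_t=\nabla\omega$, $(dA)_t=\omega\tr S\,dA$ and $\omega_t=-q^{-3}D^2v_j(N,N)$. Since $qH_G=G:D^2v_j$, equation (\ref{reg}) becomes
\begin{equation}\label{defect}
F=-\frac{D^2v_j(N,N)}{qW^2}=\frac{\omega_t}{1+\omega^2}.
\end{equation}
In particular $|F|\le2|A_j|$. We have $(\delta_jw_j)_t=\delta_j-\delta_jj\,\omega\langle\alpha_j,N\rangle\ge-C\omega$. We differentiate the definition of $F$, use (\ref{variation}) with $u=-\omega$, and divide by $\omega$. For $\ell=\log\omega$ this gives
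\begin{equation}\label{log}
\cL\ell+\langle G\nabla\ell,\nabla\ell\rangle+\tr(GS^2)+qF_t\le C\,(1+|S|+|\nabla\ell|).
\end{equation}

2.) Let $\psi$ have compact support in $\{q\ge q_0/2,\ r>2/j\}$. We multiply (\ref{log}) by $m\psi^2$ and integrate with respect to $dA\,dt$. By Lemma \ref{divform} and $|H_G|\le C+|F|$,
$$\int m\psi^2\cL\ell\ge-C\int\Big(|\psi||\nabla\psi|+\psi^2(1+|F|)\Big)|\nabla\ell| .$$
In the term containing $F_t$ we integrate by parts in $t$. By (\ref{defect}) we have $-Fq_t\ge q^2F^2$, so
$$\int m\psi^2qF_t\ge\int m\psi^2q^2F^2-C\int\Big(|\psi\psi_t|\,q|F|+\psi^2|F|\,(1+|S|+|\nabla\ell|)\Big).$$
The good terms control $\psi^2(|\nabla\ell|^2+|S|^2+q^2F^2)$. On the support of $\psi$ we have $|F|\le(2/q_0)\,q|F|$. So if $q_0$ is large, Young's inequality gives
\begin{equation}\label{stability}
\int\psi^2\big(|S|^2+q^2F^2\big)\,q\,dx\le C\int\big(\psi^2+|\nabla\psi|^2+\psi_t^2\big)\,q\,dx .
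\end{equation}

3.) We take $\psi=\vp(x)\,\xi(v_j)\,\zeta(q)$. Here $\xi=1$ on $[-1,1]$ and $\xi=0$ outside $[-2,2]$, while $\zeta$ rises from $0$ to $1$ on $[q_0/2,q_0]$. Where $\zeta'\ne0$ we have $|Dq|\le C|A_j|$. So the terms containing $\zeta'$ tend to zero by (\ref{thin}), and the right side of (\ref{stability}) is at most
$$C\int_{Z_j\cap\{q\ge1\}}\big(\vp^2+|D\vp|^2\big)\,q\,dx+o(1).$$
Let $\vp$ be the logarithmic cut-off function between the radii $\sigma r(x)$ and $\sqrt\sigma\,r(x)$. By (\ref{area}) the last integral is at most $C/|\log\sigma|$. This proves the first claim, and it shows that $\int_{U_j}q^3F^2dx$ is bounded. Splitting $U_j$ at $q=K$, we find
$$\int_{U_j}F^2q\,dx\le CK^{-2}+4K\int_{Z_j}|A_j|^2dx .$$
Letting $j\to\infty$ and then $K\to\infty$ gives the second claim.
\end{proof}

\subsection{Interior regularity of the limit}

For a set $E$ of locally finite perimeter, $\mu_E$ denotes the area measure on its reduced boundary and $N$ its outer normal.

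\begin{definition}
A vector field $n$ with $|n|\le1$ and $\dv n\in L^2_{loc}(U)$ {\it calibrates} $E$ in the open set $U$ if
\begin{equation}\label{cal}
\int\vp\,d\mu_E=\int_E\dv(\vp\,n)\,dx\qquad\mbox{for all }\vp\in C_c^\infty(U).
\end{equation}
\end{definition}
Note that $n$ need not be divergence free.

\begin{lemma}\label{calib}
\begin{itemize}
\item[a)] Let $|n_j|\le1$, let $\dv n_j$ be bounded in $L^2_{loc}(U)$, and let $E_j,n_j$ satisfy (\ref{cal}) up to errors which tend to zero for each $\vp$. Then, for a subsequence, $E_j\to E$ in $L^1_{loc}$, a weak limit $n$ of the $n_j$ calibrates $E$, and $\mu_{E_j}\rightharpoonup\mu_E$.
\item[b)] Suppose that in a neighbourhood of a straight edge $\{r=0\}$ the boundary of $E$ consists of distinct half-planes $\{\theta=\theta_i\}$. If $E$ is calibrated off the edge by a field whose divergence is square integrable in each sector, then neighbouring half-planes enclose an angle of at least $\pi$.
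\end{itemize}
\end{lemma}
\begin{proof}
a) The perimeters are locally bounded, so we may assume that $E_j$ and $n_j$ converge. For $\vp\ge0$ we have
$$\int\vp\,d\mu_E\le\lim\int\vp\,d\mu_{E_j}=\int_E\dv(\vp\,n)\,dx\le\int\vp\,d\mu_E .$$
The first inequality is lower semicontinuity. The last one follows by mollifying $n$.

b) Suppose that $V=\{|\theta|<\beta\}$, with $\beta<\pi/2$, is one of the sectors. It belongs to $E$ or to its complement, so $\int_{\partial V}\vp\,dA=\pm\int_V\dv(\vp n)\,dx$. By a cut-off argument this also holds for Lipschitz functions $\vp$ which do not vanish on the edge. Take $\vp=f(s)\,(1-\ve^{-1}r\cos\theta)_+$, where $f\ge0$ is smooth with compact support and $\int f=1$. Then
$$\frac{\ve}{\cos\beta}\le\ve\tan\beta+O(\ve^2)+C\ve\,\|\dv n\|_{L^2(V\cap\,\spt\vp)}=\ve\tan\beta+o(\ve),$$
which is false for small $\ve$.
\end{proof}

In the situation of a), the normals converge strongly. Indeed, $\int\vp|N_j-Y|^2d\mu_{E_j}\to\int\vp|N-Y|^2d\mu_E$ for every continuous field $Y$, and the limit can be made arbitrarily small.

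\begin{definition}
An open set $E\subset\Om$ with smooth boundary, lying locally on one side of $\partial E$, is {\it admissible} if
\begin{itemize}
\item[i)] $\partial E$ lies over $\ol B_{R_1}$,
\item[ii)] $\partial E$ solves (\ref{eq}) with respect to the outer normal, and $|S|\le C_0/r$,
\item[iii)] $E$ is calibrated by the lift of a field $n$ on $\R^3\setminus\Gamma$ with $\int_{B_\rho(x)\setminus\Gamma}(\dv n)^2dx\le C_0\rho$ for all balls.
\end{itemize}
\end{definition}

\begin{theorem}\label{interior}(Interior regularity)\\
For a suitable constant $C_0$ there is an admissible set $E$ with $T^{-1}E\subset E$ which agrees with $\{\theta<0\}$ over $\R^3\setminus\ol B_{R_1}$.
\end{theorem}
\begin{proof}
1.) By (\ref{thin}) and (\ref{area}), the truncations of $v_j$ at the levels $\pm2$ are bounded in $BV_{loc}$. Since $|Z_j|\to0$, along a subsequence the sets $\{v_j>t\}$ converge in $L^1_{loc}$ to one set $E$, uniformly for $|t|\le1$. From $v_j\circ T^{-1}>v_j$ we get $T^{-1}E\subset E$. Over the shell $E=\{\theta<0\}$, and we extend $E$ by this formula. We may assume that $n_j$ converges weakly to a field $n$.

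Fix a small $\ve>0$ and let $B=B_{\sigma r(x)}(x)$ be as in Lemma \ref{stab}. Since $q(1-|n_j|)\le1$, estimate (\ref{thin}) shows that
$$\int_{Z_j}(1-|n_j|)\,q\,dx+\int_{Z_j\cap\{q\le2q_0\}}q\,dx+\int_{Z_j\cap\{q_0\le q\le2q_0\}}(1+|S|)\,|\nabla q|\,q\,dx\to0 .$$
We combine this with Lemma \ref{stab}, the coarea formula and Sard's theorem. This yields a regular value $t\in[-1,1]$ of $v_j$ and a regular value $q_1\in[q_0,2q_0]$ of $q$ on $\Sigma_{j,t}$, both depending on $j$, such that the surfaces $M_j=\Sigma_{j,t}\cap B\cap\{q\ge q_1\}$ satisfy
\begin{equation}\label{good}
\int_{M_j}|S|^2\le\ve,\qquad\int_{M_j}(H_G-\cH)^2\to0,\qquad\int_{B\cap\partial M_j}(1+|S|)\to0,
\end{equation}
and such that $\mbox{area}(\Sigma_{j,t}\cap B\setminus M_j)$ and $\int_{\Sigma_{j,t}\cap B}(1-|n_j|)$ tend to zero.

By (\ref{flux}) and Lemma \ref{calib}a), $n$ calibrates $E$ in $B$, and the area measures $\mu_j$ of $M_j$ converge to $\mu=\mu_E$. We multiply $n$ by a function in $C_c^\infty(B_R)$ with values in $[0,1]$ which equals $1$ near $\ol B_{R_1}$. Then iii) follows from Lemma \ref{volume}.

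2.) For a further subsequence, $S_j\mu_j\rightharpoonup S\mu$ and $|S_j|\mu_j\rightharpoonup g\mu$, where $S_j$ is the shape operator of $M_j$. Here $|S|\le g$, and $\int_Ug^2d\mu\le\liminf\int_U|S_j|^2d\mu_j$ for open $U\subset B$. As the normals converge strongly, we can pass to the limit in the equation and in the divergence theorem on $M_j$. We obtain $\tr(GS)=\cH$ $\mu$-almost everywhere, and
\begin{equation}\label{varifold}
\int\big(\Pi\,D_x\vp-S\,\ol\nabla\vp+\vp\,(\tr S)\,N\big)\,d\mu=0\qquad\mbox{for }\vp=\vp(x,N)\in C_c^\infty(B\times\Sp).
\end{equation}
So $\mu$ is an integral varifold whose mean curvature is small in $L^2$. The monotonicity inequality $1\le C\rho^{-2}\mu(B_\rho(y))+C\int_{B_\rho(y)}(\tr S)^2d\mu$ for $y\in\spt\mu$ (see \cite[Appendix A]{KS}) and (\ref{area}) give
\begin{equation}\label{ahlfors}
c\rho^2\le\mu(B_\rho(y))\le C\rho^2\qquad\mbox{for }y\in\spt\mu,\ B_\rho(y)\subset B .
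\end{equation}

3.) We improve the integrability of $g$, using the Gauss map as in \cite{Si1}. Let $y\in\spt\mu$ and $B_{3\rho}(y)\subset B$. By (\ref{good}) and the coarea formula there are $\rho_j\in(\rho,2\rho)$ such that $D_j=M_j\cap B_{\rho_j}(y)$ has piecewise smooth boundary and
$$L_j:=\int_{\partial D_j}|S_j|\le\frac2\rho\int_{B_{2\rho}(y)}|S_j|\,d\mu_j+o(1).$$
The degree $d$ of $N:D_j\to\Sp$ is an integer valued function on $\Sp$ with total variation at most $L_j$. Since $\int|d|\le\ve$, it vanishes on at least half of the sphere. The Sobolev inequality gives
$$\Big|\int_{D_j}\det S_j\Big|=\Big|\int_{\Sp}d\,\Big|\le\int_{\Sp}d^2\le CL_j^2 .$$
On any surface $|S|^2=(\tr S)^2-2\det S$ and $|\tr S|\le\kappa|S|+|H_G|$, so $c|S|^2\le-\det S+CH_G^2$. In the limit we find
$$\int_{B_\rho(y)}(1+g)^2d\mu\le\frac C{\rho^2}\Big(\int_{B_{3\rho}(y)}(1+g)\,d\mu\Big)^2 .$$
By (\ref{ahlfors}) this is a weak reverse H\"older inequality for a doubling measure. The local Gehring lemma for such measures \cite[Theorem 3.3]{Z} yields $g\in L^{2+\nu}_{loc}(\mu)$ for some $\nu>0$.

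4.) Let $y\in\spt\mu$. The bound in iii) is scale invariant. By Lemma \ref{calib}a), a sequence of blow-ups of $E$ at $y$ converges, together with its area measures, to a calibrated set $E'$. By step 3 and the monotonicity formula, $\mu_{E'}$ is a cone. The terms containing $S$ in (\ref{varifold}) disappear in the limit. Hence $\int\langle Y(N),D_x\vp\rangle\,d\mu_{E'}=0$ for every tangent field $Y$ on $\Sp$.

This says that the measure induced on $\R^3\times\Sp$ is invariant under $(x,N)\mapsto(x+Y(N),N)$. So $\spt\mu_{E'}$ is a union of planes. By (\ref{ahlfors}) it agrees with the reduced boundary up to a null set, and there are only finitely many planes. They pass through the origin. If there were two or more, we would find an edge with an angle less than $\pi$, contrary to Lemma \ref{calib}b).

Thus $\mu$ has density one at $y$, and its mean curvature lies in $L^{2+\nu}$. By Allard's theorem \cite[Theorem 24.2]{Si2}, $\spt\mu$ is a $C^{1,\beta}$-graph near $y$ for some $\beta>0$. By (\ref{varifold}) this graph is of class $W^{2,2+\nu}$ with shape operator $S$. It solves (\ref{eq}) almost everywhere, and so it is smooth by elliptic regularity.

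5.) We now take $E$ to be open. It remains to bound $|S|$, and we argue as in \cite{CS}. Let $B'$ be the ball concentric with $B$ of half the radius. Suppose that the maximum of $\mbox{dist}(\cdot,\partial B')\,|S|$ on $\partial E\cap B'$ exceeds $1$. Rescale so that $|S|=1$ at a maximum point. Then $|S|\le2$ within distance $\frac12$ of it. Schauder estimates bound $\nabla S$ nearby, so $\int_{\partial E\cap B}|S|^2\ge c$ with $c$ independent of $\ve$. For $\ve<c$ this is impossible. Hence $|S|\le2/(\sigma r)$ on $\partial E$.
\end{proof}

We keep $C_0$ fixed from now on. A {\it model} at $x_0\in\Gamma$ is an open subset of the cover $\{(s,r,\theta):r>0\}$ of the complement of the tangent line at $x_0$ which satisfies ii) and iii). Here $\Gamma$ is replaced by that line, $G$ by $G(x_0,\cdot)$ and $\cH$ by $0$. The class of models is invariant under dilations and under translations in $s$.

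\begin{lemma}\label{compact}
A sequence of admissible sets subconverges to an admissible set. If the sets are first magnified, by factors tending to infinity about points of $\Gamma$ tending to $x_0$, they subconverge to a model at $x_0$. So does a sequence of models at $x_0$. In all cases the boundaries converge locally smoothly and with multiplicity one.
\end{lemma}
\begin{proof}
By ii), iii) and Schauder estimates, the boundaries consist locally of a bounded number of graphs with bounds on all derivatives. Suppose that two of these graphs come within distance $\rho_j\to0$ of each other. After magnification by $\rho_j^{-1/2}$ they converge to the same plane. This contradicts Lemma \ref{calib}a), because a measure $\mu_E$ has multiplicity one. Property iii) passes to the limit by the same lemma.
\end{proof}

\subsection{A bound for the winding around the curve}

The angle $\theta$ was introduced into boundary regularity theory by Hardt and Simon \cite{HS}. For anisotropic minimizers, Novack and Resende \cite{NR} bound it by a barrier, show with a Hopf lemma that blow-ups contain an extremal half-plane, and reach a union of half-planes by repeated blow-up. Lemma \ref{sectors}, step 2 of Theorem \ref{winding} and step 1 of Theorem \ref{boundary} are the counterparts of these arguments. In our setting the surface does not minimize, and we do not yet know that its total area is finite.

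On a solution of (\ref{eq}), the restriction of a function $\Phi$ satisfies
\begin{equation}\label{restrict}
G_{ik}\nabla_{ik}\Phi=G:D^2\Phi+\cH\,\langle N,D\Phi\rangle .
\end{equation}
Let $\hat r\ge r$ be smooth on $\R^3\setminus\Gamma$ and equal to $r$ near $\Gamma$. Near $\Gamma$ we write $\partial\Phi$ and $\partial^2\Phi$ for the gradient and the Hessian in the coordinates $(s,r\cos\theta,r\sin\theta)$.

\begin{lemma}\label{maxp}
There are $\ve_0,C_1>0$ such that every solution $\Sigma$ of (\ref{eq}) in $\ol B_R\setminus\Gamma$ has the following properties.
\begin{itemize}
\item[a)] The function $|x|^2+\ve_0\hat r$ has no local maximum on $\Sigma$.
\item[b)] Let $\Phi|_\Sigma$ have a local maximum at a point near $\Gamma$ where $\partial\Phi\ne0$. Suppose that $\partial^2\Phi\ge-\beta$ on $(\partial\Phi)^\perp$, with $\beta\ge0$. Then $\partial^2\Phi(e,e)\le C_1(\beta+|\partial\Phi|)$ for all unit vectors $e\perp\partial\Phi$.
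\end{itemize}
\end{lemma}
\begin{proof}
a) We have $|D\hat r|\le C$ and $D^2\hat r\ge-C$. At a maximum the gradient is normal, so $|\Pi x|\le C\ve_0$. For small $\ve_0$, (\ref{eta}) shows that the right side of (\ref{restrict}) is at least $2\eta-C\ve_0>0$.

b) The tangent plane is $(\partial\Phi)^\perp$, and $G$ is uniformly positive and bounded on it. The Christoffel symbols of the coordinates are bounded. So (\ref{restrict}) gives $0\ge c\,(\partial^2\Phi(e,e)+\beta)-C\beta-C|\partial\Phi|$.
\end{proof}

\begin{lemma}\label{sectors}
Let $E'$ be a model and $I$ a compact interval. Suppose that $\theta(\partial E')$ meets $I$, but does not meet $I'\setminus I$ for some open interval $I'\supset I$. By taking limits of dilations and $s$-translations finitely many times, one obtains a model $E^*$ such that $\partial E^*\cap\{\theta\in I\}$ is a nonempty finite union of half-planes $\{\theta=\theta_i\}$. It contains all such half-planes of $\partial E'$, and the $\theta_i$ differ by at least $\pi$.
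\end{lemma}
\begin{proof}
Let $\Sigma'$ be the union of those components of $\partial E'\cap\{\theta\in I\}$ which are not half-planes $\{\theta=\mbox{const}\}$. If $\Sigma'\neq\emptyset$, choose points of $\Sigma'$ at which $\theta$ tends to $\theta^*=\sup_{\Sigma'}\theta$. Move them to $s=0$, $r=1$ and apply Lemma \ref{compact}. On the limit sheet through the limit point, the linear function $r\sin(\theta-\theta^*)$ has a local maximum. By (\ref{restrict}) and the strong maximum principle, this sheet is the half-plane $\{\theta=\theta^*\}$.

The previous half-planes persist, and the new one differs from them because the multiplicity is one. By iii) the number of half-planes is bounded in terms of $C_0$ and $I$. So after finitely many steps $\Sigma'$ is empty. The last assertion is Lemma \ref{calib}b).
\end{proof}

From now on $E$ is the set from Theorem \ref{interior}.

\begin{theorem}\label{winding}(Angle estimate)\\
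There is a number $\Theta$ with $\{\theta<-\Theta\}\subset E\subset\{\theta<\Theta\}$.
\end{theorem}
\begin{proof}
1.) The sets $T^kE$ are admissible and increase with $k$. As $k\to\pm\infty$ they converge to $T$-invariant admissible sets. We claim that such a set has empty boundary.

Otherwise its boundary projects to a bounded surface $Z$ which is closed in $\R^3\setminus\Gamma$. By Lemma \ref{maxp}a) there is $x_0\in\Gamma\cap\ol Z$ such that $f(x):=|x_0|^2-|x|^2\ge\ve_0r$ on $Z$. Let
$$\lambda:=\liminf_{Z\ni x\to x_0}f(x)/r(x)\in[\ve_0,\infty].$$

Suppose first that $\lambda<\infty$, and let the points $x_j$ realise the lower limit. Magnify by $1/r(x_j)$ about the point of $\Gamma$ nearest to $x_j$. A subsequence converges to a $T$-invariant model $E'$, and $f/r(x_j)$ converges to an affine function $f'$. On $\partial E'$ we have $\lambda r-f'\le0$, with equality at some point. This function is convex, so by (\ref{restrict}) it vanishes on a whole component. There $G:D^2r=0$, which means that $N$ points in the $\theta$-direction. So the component is a half-plane $\{\theta=\mbox{const}\}$, and $f'$ vanishes on the axis.

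The inequality $\lambda r\le f'$ now confines $\theta(\partial E')$ to $I+2\pi\mathbb Z$, where $I$ is a compact interval of length less than $\pi$. Lemma \ref{sectors} gives a $T$-invariant model whose boundary consists of exactly one half-plane in each period. This is impossible, since $T$-invariance requires an even number.

Suppose next that $\lambda=\infty$, and let $s(x_0)=0$. Then $r=o(|s|)$ on $Z$ near $x_0$. Given a small $\gamma>0$, choose $\rho\le1$ such that $r\le\gamma\rho$ on $Z\cap\{|s|\le\rho,\ r\le\rho\}$. This set contains a point with $s=s_0$, $|s_0|<\rho/2$. The function $\Phi=r-4\gamma(s-s_0)^2/\rho$ is positive at that point, and nonpositive for $|s|=\rho$ and on $\Gamma$. So it has an interior maximum. Lemma \ref{maxp}b), with $e$ in the $\theta$-direction, gives $1/(\gamma\rho)\le C_1(8\gamma/\rho+2)$. This is false for small $\gamma$, and the claim follows.

Since $\Om$ is connected and $E=\{\theta<0\}$ far out, the two limits are $\Om$ and $\emptyset$. By Lemma \ref{compact}, the theorem therefore holds over every compact subset of $\R^3\setminus\Gamma$. It remains to bound $\theta$ on $\partial E$ near $\Gamma$.

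2.) Fix a large $K$ and then a small $r_0\le1/K$. By step 1 there is $\theta_1$ such that $u:=\theta+Kr-\theta_1\le0$ on $\partial E\cap\{r=r_0\}$. Let
$$\Phi=r\,g(u),\qquad g(u)=\tanh(u/2).$$
Suppose that $\Phi$ is positive somewhere on $\partial E\cap\{r\le r_0\}$. Since $\Phi\le r$, step 1 shows that its maximum is attained. At that point $0<g<1$, $g'=(1-g^2)/2$ and $g+g''\ge g/2$.

Let $e\perp\partial\Phi$ be a unit vector with no $s$-component, with polar components $e_1,e_2$, and put $e_3=Kre_1+e_2$. From $ge_1+g'e_3=0$ we get $1\le2|e_1|+|e_3|\le2|e_3|/g$. A direct computation gives
$$\partial^2\Phi(e,e)=\frac{g+g''}{r}\,e_3^2+K\big((2g'-Krg)e_1^2-2ge_1e_2+g'e_2^2\big)\ge\frac{g^3}{8r}+K(g'-2g).$$
This is at least $K/5$ if $g\le\frac18$, and also if $g\ge\frac18$ and $r_0$ is small. As $\Phi$ does not depend on $s$, Lemma \ref{maxp}b) applies with $\beta=0$. Since $|\partial\Phi|\le2$, we get a contradiction for $K>10C_1$. Hence $\theta\le\theta_1$ on $\partial E\cap\{r\le r_0\}$. The lower bound follows in the same way.
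\end{proof}

\subsection{Boundary regularity}

\begin{theorem}\label{boundary}(Boundary regularity)\\
Over a neighbourhood of each point of $\Gamma$, the surface $\partial E$ consists of a single sheet, which extends to a smooth surface with boundary on $\Gamma$. Along $\Gamma$ its normal points in the direction of increasing $\theta$.
\end{theorem}
\begin{proof}
Fix $x_0\in\Gamma$ with $s(x_0)=0$. Let $\theta^+(\rho)$ and $\theta^-(\rho)$ be the supremum and the infimum of $\theta$ on $\partial E\cap Q_\rho$, where $Q_\rho=\{|s|\le2\rho,\ r\le\rho\}$. They are finite by Theorem \ref{winding}, and they have monotone limits $\theta^\pm(0)$ as $\rho\to0$.

1.) {\it Every blow-up contains the two extremal half-planes.} Fix $0<\gamma<\min\{\frac14,\frac1{24C_1}\}$. Let $\ve=\ve^+(\rho)$ be the largest number in $[0,\frac12]$ such that $\theta\le\theta^+(\rho)-\ve$ on $\partial E\cap\{|s|\le\rho,\ r=\gamma\rho\}$. Define $\ve^-(\rho)$ correspondingly. We claim that for small $\rho$
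\begin{equation}\label{hopf}
\ve^\pm(\rho)\le\rho+20\,|\theta^\pm(\rho)-\theta^\pm(\gamma\rho)| .
\end{equation}
We treat the upper sign and may assume $\ve\ge\rho$. Put $y=r\cos(\theta-\theta^+(\rho))$ and $z=r\sin(\theta-\theta^+(\rho))$, and consider
$$\Phi=z+\frac\ve4\,y\,\Big(\frac12-\frac{s^2}{\rho^2}+\frac y{2\gamma\rho}\Big)\qquad\mbox{on }\ \partial E\cap\Big\{|s|\le\rho,\ r\le\gamma\rho,\ \theta\ge\theta^+(\rho)-\frac\pi4\Big\}.$$
For $|s|=\rho$ both terms are nonpositive. For $r=\gamma\rho$ and for $\theta=\theta^+(\rho)-\pi/4$ we have $z\le-\ve y$, so $\Phi\le0$. Also $\Phi\to0$ as $r\to0$. Moreover $|\partial\Phi|\le2$, $|\Phi_y|\le1$, $\partial^2\Phi\ge-\ve/\rho$ and $\Phi_{yy}=\ve/(4\gamma\rho)$. At a positive maximum, Lemma \ref{maxp}b) would give $\ve/(8\gamma\rho)\le C_1(\ve/\rho+2)\le3C_1\ve/\rho$, which is false. So $\Phi\le0$. In $Q_{\gamma\rho}$ this yields $z\le-\ve y/16$, and (\ref{hopf}) follows.

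In particular $\ve^\pm(\rho)\to0$. Let $E'$ be any limit of magnifications of $E$ about $x_0$. On $\partial E'$ we have $\theta^-(0)\le\theta\le\theta^+(0)$, and both values are attained. By the strong maximum principle, $\partial E'$ contains the half-planes $\{\theta=\theta^\pm(0)\}$.

2.) {\it The total angle is a multiple of $2\pi$.} Lemma \ref{sectors} turns $E'$ into a model
$$E^*=\{\theta<\theta_0\}\cup\{\theta_1<\theta<\theta_2\}\cup\dots\cup\{\theta_{2k-1}<\theta<\theta_{2k}\}$$
with $\theta_0=\theta^-(0)$, $\theta_{2k}=\theta^+(0)$ and $\theta_{i+1}-\theta_i\ge\pi$. Since $T^{-1}E^*\subset E^*$, the map $T^{-1}$ takes each bounded sector into an earlier one. So $\theta_{2i}-2\pi\le\theta_{2i-2}$. Therefore
\begin{equation}\label{k}
\theta_{i+1}-\theta_i=\pi\quad\mbox{for all }i,\qquad\theta^+(0)-\theta^-(0)=2\pi k,
\end{equation}
with an integer $k=k(x_0)\ge0$.

3.) {\it The extremal sheets approach each other at a power rate.} We now put $y=r\cos(\theta-\theta^\pm(0))$ and $z=r\sin(\theta-\theta^\pm(0))$; by (\ref{k}) the sign does not matter. Let $u^+(s,y)$ be the largest height $z$ of a point of $\partial E$ above $(s,y)$ with $|\theta-\theta^+(0)|<\pi/4$. Let $u^-(s,y)$ be the smallest height of such a point with $|\theta-\theta^-(0)|<\pi/4$.

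By step 1 and Lemma \ref{compact}, the functions $\rho^{-1}u^\pm(\rho\,\cdot)$ are defined and smooth on any given compact subset of $\{y>0\}$ for small $\rho$. They tend to zero smoothly as $\rho\to0$. Near either graph, $E$ is the region below it. So $T^{-k}E\subset E$ implies
$$d:=u^--u^+\ge0 ,$$
and $u^+$ and $u^-$ solve the same equation. It is (\ref{eq}) written in tubular coordinates,
\begin{equation}\label{graph}
b^{il}(s,y,u,Du)\,\partial_{il}u=b(s,y,u,Du),
\end{equation}
which has smooth coefficients and is uniformly elliptic for $|Du|\le1$.

On the rectangle $\{|s|\le2\rho,\ \gamma\rho/2\le y\le\rho/2\}$ the functions
$$h^\pm:=\pm\big(y\tan(\theta^\pm(\rho)-\theta^\pm(0))-u^\pm\big)$$
are nonnegative and satisfy $|b^{il}\partial_{il}h^\pm|\le C$. By the definition of $\ve^\pm$, we have $h^\pm\le C\rho\,\ve^\pm(\rho)$ at some point with $|s|\le\rho$ and $\frac34\gamma\rho\le y\le\gamma\rho$. The Harnack inequality \cite[Theorems 9.20 and 9.22]{GT} gives $h^\pm(0,\gamma\rho)\le C\rho\,(\ve^\pm(\rho)+\rho)$. We add these two inequalities and use (\ref{hopf}). For the excess $e(\rho):=\theta^+(\rho)-\theta^-(\rho)-2\pi k\ge0$ we obtain
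$$e(\rho)+\frac{d(0,\gamma\rho)}{\gamma\rho}\le C\big(e(\rho)-e(\gamma\rho)+\rho\big).$$
Because $d\ge0$, this gives $e(\gamma\rho)\le(1-1/C)\,e(\rho)+\rho$. By iteration $e(\rho)=O(\rho^\beta)$ for some $\beta\in(0,1)$. Inserting this into the same inequality, we get
\begin{equation}\label{decay}
d(0,y)=O(y^{1+\beta}).
\end{equation}

4.) {\it The extremal sheets coincide.} The function $d$ solves a homogeneous linear elliptic equation. After magnification by $1/\rho$, its leading coefficients converge to fixed constants and its other coefficients to zero, locally uniformly in $\{y>0\}$. By the strong maximum principle, $d(0,y)$ is either zero for all small $y$ or positive for all small $y$.

Assume the latter. By the Harnack inequality, the functions $d(\rho\,\cdot)/d(0,\rho)$ subconverge to positive solutions $h$ of a fixed equation with constant coefficients in $\{y>0\}$, with $h(0,1)=1$. After a linear change of variables $h$ is harmonic. Its Poisson representation gives $h(0,\sigma)\ge2c_0\sigma$ for all $\sigma\in(0,1)$, where $c_0>0$ does not depend on $h$ or $\sigma$. So for each fixed $\sigma$ and all small $\rho$,
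$$\frac{d(0,\sigma\rho)}{\sigma\rho}\ge c_0\,\frac{d(0,\rho)}{\rho}.$$
If we choose $\sigma^\beta<c_0$ and iterate, this contradicts (\ref{decay}). Hence $d(0,y)=0$ for small $y$.

5.) {\it The number $k$ is constant.} Fix a small $\rho$. Let $P$ be the component of $\partial E$ in the interior of $Q_\rho$ which contains the points $(0,y,u^-(0,y))$ of the lower sheet for small $y$. By step 4, $P$ meets $T^{-k}\partial E$. Since $T^{-k}E\subset E$, the strong maximum principle gives $T^kP\subset\partial E$. So on $P$
$$\theta^-(\rho)\le\theta\le\theta^+(\rho)-2\pi k,\qquad\mbox{and hence}\qquad|\theta-\theta^-(0)|\le e(\rho).$$
Together with $|S|\le C_0/r$, this forces $P\cap Q_{\rho/2}$ to have small slope over the $(s,y)$-plane. Above the rectangle $\{|s|<\rho/4,\ 0<y<\rho/4\}$ the projection of $P$ is therefore a proper local diffeomorphism. So this part of $P$ consists of graphs $z=u(s,y)$ over the whole rectangle, with $|u|\le y$ and $|Du|\le1$.

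Thus $P$ and $T^kP$ both reach every point $x_1\in\Gamma$ near $x_0$. This gives $2\pi k\le2\pi k(x_1)\le2\pi k+e(\rho)$. So $k$ is locally constant, and hence constant on $\Gamma$.

6.) {\it Conclusion.} By Theorem \ref{winding}, the projection of $\partial E$ together with $\Gamma$ is compact. By Lemma \ref{maxp}a) there is a point $x_0\in\Gamma$ with $|x_0|=R_0$ such that
\begin{equation}\label{inclusion}
|x|^2+\ve_0r\le|x_0|^2\qquad\mbox{on }\partial E .
\end{equation}
The vector $x_0$ is normal to $\Gamma$. So the inequality $2\langle x_0,x\rangle+\ve_0r\le0$, which holds on the boundary of every blow-up at $x_0$, is inherited by $\partial E^*$. It cannot hold on two opposite half-planes. By (\ref{k}) we get $k(x_0)=0$, and so $k\equiv0$.

Now let $x_0$ be arbitrary again. All of $\partial E\cap Q_\rho$ satisfies $|\theta-\theta^-(0)|\le e(\rho)$. As in step 5, it consists of graphs over the rectangle. There is only one, since the blow-ups converge to a half-plane with multiplicity one, and $E$ lies below it. It is a Lipschitz solution of (\ref{graph}) which vanishes for $y=0$. Krylov's boundary estimate \cite[Theorem 9.31]{GT} and the interior estimates show that its gradient is H\"older continuous up to $y=0$. Schauder theory then gives smoothness up to $y=0$.
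\end{proof}

\subsection{The Plateau problem for surfaces of prescribed weighted mean curvature}

We can now prove the main result.

\begin{theorem}\label{main}
Assumptions:
\begin{itemize}
\item[a)] Let $\Gamma\subset B_R\subset\R^3$ be an oriented Jordan curve of class $C^\infty$.
\item[b)] Let $G$ be a weight matrix of class $C^\infty$ on $B_R\times\Sp$ satisfying (\ref{weight}).
\item[c)] Let $\cH\in C^\infty(B_R\times\Sp)$ satisfy $R|\cH|\le\tr G$ or, more generally, condition (\ref{barrier}).
\end{itemize}
Then there is a compact, connected, oriented, embedded surface $\Sigma\subset B_R$ with oriented boundary $\Gamma$ which is of class $C^\infty$ up to the boundary and satisfies $H_G=\cH(x,N)$.
\end{theorem}
\begin{proof}
Let $E$ be the set from Theorem \ref{interior}. By Theorems \ref{winding} and \ref{boundary}, attaching one copy of $\Gamma$ to $\partial E$ gives a compact, oriented, smooth surface $\Sigma$ with boundary. The projection immerses it in $\R^3$. By (\ref{inclusion}) its image lies in $\ol B_{R_0}$, where we did not cut off $\cH$. So $\Sigma$ solves the original equation. By Lemma \ref{maxp}a) it has no closed component, and hence it is connected.

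Suppose that two points of $\partial E$ have the same projection. Then $\partial E$ meets $T^{-l}\partial E$ for some $l\ge1$. Since $T^{-l}E\subset E$, the strong maximum principle gives $\partial E=T^{-l}\partial E$. This contradicts Theorem \ref{winding}. No point of $\partial E$ projects to $\Gamma$, so $\Sigma$ is embedded.

By Theorem \ref{boundary}, the orientation induced on $\Gamma$ is determined by the sense in which $\theta$ is measured. We are free to choose this sense at the outset.
\end{proof}

{\it Remarks:}
\begin{itemize}
\item[1.)] For $\cH\equiv0$, assumption c) holds in every ball. So for each smooth weight $G(N)$ of the kind considered in \cite{BD}, every smooth knot has a Seifert surface which is a weighted minimal surface.
\item[2.)] The bound $R|\cH|\le\tr G$ cannot be relaxed by any factor greater than one. Indeed, let $G=\Pi$, let $\cH$ be constant, and let $\Gamma$ be a circle of radius $\rho<R$. Integrating $\Delta x=\cH N$ over a solution of any genus gives $|\cH|\,\pi\rho^2\le2\pi\rho$. This is the obstruction of Heinz \cite{He}.
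\item[3.)] We make no assertion about uniqueness or about the genus of $\Sigma$, which is at least the genus of the knot $\Gamma$. The proof uses the dimension in (\ref{cordes}), in Lemmas \ref{divform} and \ref{stab}, and in Theorem \ref{interior}. In $\R^4$ even minimizers of elliptic functionals can be singular, as Morgan \cite{Mo} has shown.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{AL} M. Avellaneda, F.-H. Lin: {\it Compactness methods in the theory of homogenization II: Equations in non-divergence form}. Comm. Pure Appl. Math. 42, 139--172, 1989.
\bibitem{BD} M. Bergner, J. Dittrich: {\it On surfaces of prescribed weighted mean curvature}. arXiv:0711.2406, 2007.
\bibitem{Br} K. Brakke: {\it Soap films and covering spaces}. J. Geom. Anal. 5, 445--514, 1995.
\bibitem{CS} H. I. Choi, R. Schoen: {\it The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}. Invent. Math. 81, 387--394, 1985.
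\bibitem{CM} U. Clarenz, H. von der Mosel: {\it On surfaces of prescribed $F$-mean curvature}. Pacific J. Math. 213, 15--36, 2004.
\bibitem{Co} H. O. Cordes: {\it \"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen}. Math. Ann. 131, 278--312, 1956.
\bibitem{DS} F. Duzaar, K. Steffen: {\it Boundary regularity for minimizing currents with prescribed mean curvature}. Calc. Var. 1, 355--406, 1993.
\bibitem{Ei} M. Eichmair: {\it The Plateau problem for marginally outer trapped surfaces}. J. Differential Geom. 83, 551--583, 2009.
\bibitem{GT} D. Gilbarg, N. S. Trudinger: {\it Elliptic Partial Differential Equations of Second Order}. Second edition, Springer, 1983.
\bibitem{Ha} R. Hardt: {\it On boundary regularity for integral currents or flat chains modulo two minimizing the integral of an elliptic integrand}. Comm. Partial Differential Equations 2, 1163--1232, 1977.
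\bibitem{HS} R. Hardt, L. Simon: {\it Boundary regularity and embedded solutions for the oriented Plateau problem}. Ann. of Math. 110, 439--486, 1979.
\bibitem{He} E. Heinz: {\it On the nonexistence of a surface of constant mean curvature with finite area and prescribed rectifiable boundary}. Arch. Rational Mech. Anal. 35, 249--252, 1969.
\bibitem{Hi} S. Hildebrandt: {\it Randwertprobleme f\"ur Fl\"achen mit vorgeschriebener mittlerer Kr\"ummung und Anwendungen auf die Kapillarit\"atstheorie I}. Math. Z. 112, 205--213, 1969.
\bibitem{KS} E. Kuwert, R. Sch\"atzle: {\it Removability of point singularities of Willmore surfaces}. Ann. of Math. 160, 315--357, 2004.
\bibitem{Mo} F. Morgan: {\it The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}. Math. Ann. 289, 341--354, 1991.
\bibitem{NR} M. Novack, R. Resende: {\it Existence of flat blowups at boundary points of anisotropic minimizing hypercurrents}. arXiv:2609.18838, 2026.
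\bibitem{SY} R. Schoen, S.-T. Yau: {\it Proof of the positive mass theorem II}. Comm. Math. Phys. 79, 231--260, 1981.
\bibitem{Si1} L. Simon: {\it A H\"older estimate for quasiconformal maps between surfaces in Euclidean space}. Acta Math. 139, 19--51, 1977.
\bibitem{Si2} L. Simon: {\it Lectures on Geometric Measure Theory}. Australian National University, 1983.
\bibitem{Wh} B. White: {\it Existence of smooth embedded surfaces of prescribed genus that minimize parametric even elliptic functionals on 3-manifolds}. J. Differential Geom. 33, 413--443, 1991.
\bibitem{Z} A. Zatorska-Goldstein: {\it Very weak solutions of nonlinear subelliptic equations}. Ann. Acad. Sci. Fenn. Math. 30, 407--436, 2005.
\end{thebibliography}
\end{document}
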